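# Cubic Crystals and Exponentially Slow Droplets in a Frustrated Ising Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** A droplet of one phase immersed in another is normally rounded by thermal fluctuations, and is expected to shrink in time proportional to the square of its diameter. Rottman and Wortis (1984) and Shore and Sethna (1991) predicted that both statements fail for the three-dimensional Ising model once antiferromagnetic bonds of strength $J_2$ are added between next-nearest neighbors. This work proves the two predictions for all $0<J_2<J_1/4$, where $J_1$ is the ferromagnetic coupling, at fixed low temperature.

We first show that the equilibrium shape of a large droplet is exactly a cube. Turning to Glauber dynamics, we prove that a thermalized cube of side $L$ survives for time at least $\exp\big((1-\epsilon)4J_2\beta L\big)$, where $\epsilon$ is arbitrarily small for large inverse temperature $\beta$. The constant $4J_2$ is the predicted one. Consequently, relaxation under plus boundary conditions is exponentially slow, and the spin autocorrelation in the plus phase is at least $\exp(-C\log^2t)$. The results rest on one estimate, which compares an arbitrary droplet with a cube so that the entropies of their faces cancel.

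## I. Introduction

### A. Slow Relaxation without Disorder

The standard picture of phase ordering is that domain walls move by curvature. A droplet of diameter $L$ then disappears in time of order $L^2$, which is known as the Lifshitz law [1]. Much slower relaxation is usually attributed to impurities that pin the walls. A clean system may also get stuck at zero temperature, but its barriers are typically bounded, and heating is expected to restore the Lifshitz law at large scales.

Shore and Sethna [2], and then Shore, Holzer and Sethna [3], proposed a simple exception. Weak antiferromagnetic bonds between next-nearest neighbors give an energy to the *edges* of a domain wall. To peel a layer off a cube, a step must cross a face, and this costs about $4J_2L$. They argued that the barrier remains proportional to $L$ up to a positive temperature. The time to shrink a cube would then be exponential in its side.

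### B. The Ising Model with Competing Interactions

This prediction is tied to one about equilibrium. Using mean-field theory, Rottman and Wortis [4] found that the crystal of the same model keeps sharp edges and corners up to a positive *corner-rounding* temperature. Such a transition is observed in sodium chloride [5]. The support for the dynamical prediction in [2], [3] consists of simulations and approximate free energy calculations. To the best of our knowledge, neither prediction has been proved at any fixed positive temperature.

Rigorous work has concentrated on the nearest-neighbor model. In three dimensions its Wulff construction was justified in [6], [7]. Interfaces parallel to the coordinate planes are rigid [8], and the crystal has facets [9], [10], but these are joined by rounded parts (see [11] for the low-temperature asymptotics). For the dynamics, the Lifshitz law was proved up to logarithms at zero temperature in [12]. Recently, Ganguly and Gheissari [13] established polynomial mixing of the planar model with plus boundary conditions at all subcritical temperatures. Huse and Fisher [14] predicted that autocorrelations in the three-dimensional plus phase decay exponentially.

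### C. The Droplet Problem and Contributions

If $L$ is fixed and $\beta\to\infty$, the problem reduces to energy minimization. We take $L\to\infty$ at fixed $\beta$. The faces of the droplet then carry a positive density of thermal bumps, with total entropy of order $L^2$. This overwhelms a barrier of order $\beta L$, so a plain Peierls argument is insufficient. Moreover, the competing bonds rule out the usual monotonicity arguments.

*1) Equilibrium:* We prove that a droplet conditioned to have volume at least $L^3$ differs from a cube in $o(L^3)$ sites (Theorem 1). The temperature threshold does not depend on the required accuracy, so no macroscopic rounding remains.

*2) Dynamics:* We prove the exponential lower bound on the lifetime of a thermalized cube (Theorem 2). Thus, an arbitrarily weak finite-range perturbation, which respects all symmetries of the Ising model, destroys the Lifshitz law at low temperature. It also destroys polynomial mixing under plus boundary conditions and the spectral gap of the plus phase. Table I lists the results.

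**Table I: Main results at fixed low temperature**

| Quantity | Result | Statement |
|---|---|---|
| Shape of a droplet of volume $L^3$ | A cube, up to $o(L^3)$ sites | Theorem 1 |
| Lifetime of a cube of side $L$ | $\geq e^{(1-\epsilon)4J_2\beta L}$ | Theorem 2 |
| Relaxation time in a plus box of side $n$ | $\geq e^{J_2\beta n}$ | Corollary 1 |
| Autocorrelation in the plus phase | $\geq e^{-C\log^2t}$ | Corollary 2 |

From the growing barriers, [2], [3] further inferred that coarsening after a random quench is logarithmically slow. We do not prove that statement, nor a matching upper bound on the lifetime.

The proofs flatten all isolated bumps of a droplet and move them onto the faces of a cube. Moving excitations instead of deleting them is Dobrushin's idea for a single flat interface [8]; see also [15]. Here it is carried out in three directions at once, for surfaces of arbitrary shape. The scales that define isolation, and the resulting entropy bound, follow the multiscale arguments of Fröhlich and Spencer [16] and Gács [17].

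### D. Organization

Section II defines the model and its contour representation. Section III states the comparison estimate. Sections IV and V apply it to the crystal shape and to the dynamics, respectively. Section VI discusses open questions. The comparison estimate is proved in Appendices A–C.

## II. The Model

### A. Notation

Write $[k:l]$ for an interval of integers, $[L]:=[1:L]$ and $Q_L:=[L]^3$. Distances and diameters are measured in the maximum norm $\|\cdot\|$, whose closed balls are $B(x,r)$. Symmetric difference is denoted by $\triangle$.

A *line* is an axis-parallel line of $\mathbb Z^3$. The projection $\pi_i:\mathbb Z^3\to\mathbb Z^2$ deletes coordinate $i$, and $(v,z)_i$ is the site with projection $v$ and $i$-th coordinate $z$. The *sections* of $X\subset\mathbb Z^3$ are $X_i(v):=\{z:(v,z)_i\in X\}$.

Throughout, $\ell:=\lceil\sqrt L\rceil$. The constants $c,C>0$ may change from line to line. They depend only on $J_1$, $J_2$ and a parameter $\delta\in(0,1/10]$. We always choose $\delta$ first, then a large $\beta$, and finally a large $L$.

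### B. Gibbs Measures and Glauber Dynamics

Fix $0<J_2<J_1/4$. The formal Hamiltonian of $\sigma\in\{-1,+1\}^{\mathbb Z^3}$ is
$$-J_1\sum_{\|x-y\|_2=1}\sigma(x)\sigma(y)+J_2\sum_{\|x-y\|_2=\sqrt2}\sigma(x)\sigma(y),$$
with sums over unordered pairs. Let $\mu_\Lambda$ be the Gibbs measure in a box $\Lambda$ at inverse temperature $\beta$, with all outside spins equal to $+1$. For large $\beta$, the expansion recalled below shows that $\mu_\Lambda$ converges to a translation-invariant measure $\mu=\mu_{\mathbb Z^3}$, the *plus phase*.

The Glauber dynamics $(\sigma_t)_{t\ge0}$ is any continuous-time single-flip dynamics whose rates have finite range, are translation invariant, are at most 1, and satisfy detailed balance. The Metropolis and heat-bath rules are examples.

### C. Contours and Their Weights

Identify each site with the closed unit cube centered at it. For $X\subset\mathbb Z^3$, let $\partial X$ be the set of unit faces, or *plaquettes*, that separate $X$ from its complement.

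Each unit edge of a cube is surrounded by four sites. Give it weight 1 if an odd number of them belong to $X$, weight 4 if exactly a diagonal pair does, and weight 0 otherwise. For finite $X$, let $E(X)$ be the total weight and $A(X):=|\partial X|$.

A nearest-neighbor pair lies in four such squares of sites, and a next-nearest-neighbor pair lies in one. Checking the patterns on a square shows that the configuration with minus set $X$ has energy
$$H(X)=aA(X)+bE(X),\qquad a:=2J_1-8J_2>0,\quad b:=2J_2,\tag{1}$$
relative to the all-plus configuration. In particular, $H(Q_L)=6aL^2+12bL$.

A *contour* is a finite connected component of $\partial X$, viewed as a subset of $\mathbb R^3$. A contour $\gamma$ bounds a unique finite set $V(\gamma)$, its *interior*. A finite $X$ is the symmetric difference of the interiors of its contours, and $A$ and $E$ are additive over them. Hence $\mu_\Lambda$ is a gas of disjoint contours with activities $e^{-\beta H(V(\gamma))}$, and we have the Peierls bound
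$$\mu_\Lambda(\gamma_1,\dots,\gamma_k\text{ are present})\le\prod_je^{-\beta a|\gamma_j|}\tag{2}$$
for distinct contours. At most $C^k$ contours with $k$ plaquettes touch a given plaquette or enclose a given site.

We use the cluster expansion of Kotecký and Preiss [18] in the following form. A *cluster* $K$ is a finite set of contours with connected union, and $\|K\|:=\sum_{\gamma\in K}|\gamma|$. For large $\beta$ there are numbers $\phi(K)$, invariant under lattice isometries, with two properties. First, the gas restricted to any finite family $\mathcal G$ of contours has partition function $\exp\sum_{K\subset\mathcal G}\phi(K)$. Second, every plaquette $p$ satisfies
$$\sum_{K\text{ touches }p}|\phi(K)|e^{\|K\|}\le1.\tag{3}$$

Let $\Lambda$ be a box or $\mathbb Z^3$. Let $\mathcal G$ be a family of contours in $\Lambda$ that includes all those of diameter less than $\ell$. Define
$$W(X):=\exp\Big(-\beta H(X)-\sum_{p\in\partial X}\psi(p,X)\Big),\qquad \psi(p,X):=\sum_{\substack{K\subset\mathcal G\\K\text{ touches }p}}\frac{\phi(K)}{|\{p'\in\partial X:K\text{ touches }p'\}|}.$$
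The factor $\exp(-\sum_p\psi(p,X))$ is the probability that the gas restricted to $\mathcal G$ avoids $\partial X$. Since $|\psi|\le1$, for large $\beta$ and $L$ we have
$$W(Q_L)\ge2e^{-7\beta aL^2}.\tag{4}$$

## III. Comparing a Droplet with a Cube

We compare $W(X)$ with the weight of a cube that carries the same bumps as $X$. A frame specifies which lines take part in the comparison.

**Definition 1 (Frame).** Let $M\ge\ell$ and $q\ge1$ be integers with $N:=qM\in[L:2L]$. A *frame* is a triple $S_1,S_2,S_3\subset[-2L^3:2L^3]^2$, each a disjoint union of $M\times M$ squares called *cells*, with $3q^2$ cells in total. The $3N^2$ lines $\pi_i^{-1}(v)$, $v\in S_i$, are the *frame lines*. The *standard frame* has $M=N=L$ and $S_i=[L]^2$.

Fix a frame, and assume that $\Lambda$ contains all sites within distance $L$ of $Q_N$. Let $\mathcal X$ be the class of sets $X\subset\Lambda\cap B(0,L^3)$ all of whose contours have diameter at least $\ell$.

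**Definition 2 (Regularity and Complexity).** A point $v\in S_i$, or the line above it, is *regular* for $X$ if:

1. $B(v,1)$ lies in one cell;
2. the nine sections $X_i(v')$, $v'\in B(v,1)$, are the same interval of at least $\ell$ integers;
3. the sites of $X$ on these nine lines are at distance at least $\ell$ from $\Lambda^c$.

Let $I_i(X)\subset S_i$ be the set of points that are not regular. The *complexity* $n(X)$ is the sum of $E(X)$, of $\sum_i|I_i(X)|$, and of the number of plaquettes of $\partial X$ that are not crossed by a regular line.

Note that a connected set of regular points has a common section, and that the rim of every cell of $S_i$ lies in $I_i(X)$.

**Proposition 1 (Comparison with a Cube).** For large $\beta$ and $L$, one can assign to each $X\in\mathcal X$ a *core* $Y\in\mathcal X$ and an *image* $X'$ with the following properties.

1. Every segment of $\lambda\ge\ell$ consecutive sites of a line contains at most $\delta\lambda$ sites of $X\triangle Y$. Also, $|X\triangle Y|\le C\ell L^2$.
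2. At most $e^{Cn}$ cores have complexity $n$.
3. $\partial X'$ is connected, and $X'\triangle Q_N$ lies within distance $\ell/2$ of $\partial Q_N$. For the standard frame, every line contains at most $\delta L$ sites of $Q_L\setminus X'$.
4. The map $X\mapsto(Y,X')$ is injective, and
$$W(X)\le\exp\Big(-\beta\big(H(Y)-H(Q_N)\big)+Cn(Y)\Big)W(X').\tag{5}$$

The proof occupies Appendices A–C. The error in (5) involves the complexity of the core, which can be of order $L$ even though its area is of order $L^2$.

To bound the complexity, call a plaquette of $\partial Y$ *surplus* unless it is the first or the last one crossed by a frame line. Let $A_{\rm s}$ be the number of surplus plaquettes. Let $n_{\rm short}$ count the frame lines with fewer than $\ell$ sites in $Y$. Let $n_{\rm wall}$ count those on which $Y$ is an interval that comes within distance $\ell$ of $\Lambda^c$.

**Lemma 1 (Complexity Bound).** We have $A_{\rm s}\le A(Y)-6N^2+2n_{\rm short}$ and
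$$n(Y)\le C\big(A_{\rm s}+E(Y)+n_{\rm short}+n_{\rm wall}+N^2/M\big).$$

*Proof:* The first claim holds because at least $3N^2-n_{\rm short}$ frame lines meet $Y$.

For the second, the rims of the cells contain at most $12N^2/M$ points. A frame line with a nonempty section that is not an interval crosses a surplus plaquette. If two adjacent parallel lines have different sections, the symmetric difference of the sections has a largest element, and there we find a square with an odd number of sites in $Y$. Each such square is charged by boundedly many points. All other irregular points are counted by $n_{\rm short}$ or $n_{\rm wall}$. This bounds $\sum_i|I_i(Y)|$. Finally, at most $A_{\rm s}+2\sum_i|I_i(Y)|$ plaquettes are not crossed by regular lines. ∎

## IV. The Equilibrium Crystal Is a Cube

Let $\mathcal V_L$ be the event that the origin is enclosed by a contour $\gamma$ with $|V(\gamma)|\ge L^3$.

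**Theorem 1 (Cubic Crystal).** There exists $\beta_0=\beta_0(J_1,J_2)$ with the following property. For every $\beta\ge\beta_0$ and $\eta>0$ there is $\kappa>0$ such that, for all large $L$, with $\mu(\cdot\,|\mathcal V_L)$-probability at least $1-e^{-\kappa L^2}$, every contour $\gamma$ with $0\in V(\gamma)$ and $|V(\gamma)|\ge L^3$ satisfies
$$\min_{x\in\mathbb Z^3}\big|V(\gamma)\triangle(Q_L+x)\big|\le\eta L^3.$$

The proof uses two facts about finite sets $G\subset\mathbb Z^3$. The Loomis–Whitney inequality gives $A(G)\ge2\sum_i|\pi_iG|\ge6|G|^{2/3}$. Its stable form, due to Ellis, Friedgut, Kindler and Yehudayoff [19], states that if $A(G)\le6(1+\epsilon)|G|^{2/3}$, then $G$ differs from some cube in at most $C\sqrt\epsilon|G|$ sites.

*Proof:* Take $\delta=1/10$ and $\Lambda=\mathbb Z^3$, and let $\mathcal G$ contain all contours. If $\partial X$ is connected, then $W(X)$ is the probability that $\partial X$ is present. Hence $\mu(\mathcal V_L)\ge e^{-7\beta aL^2}$ by (4). By (2), the origin is enclosed by a contour with more than $16L^2$ plaquettes with probability at most $e^{-8\beta aL^2}$.

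It remains to bound the total weight of the *bad* sets. These are the sets $X\ni0$ with connected boundary, $|X|\ge L^3$ and $A(X)\le16L^2$, which differ from every translate of $Q_L$ in more than $\eta L^3$ sites. They all belong to $\mathcal X$. The $o(\cdot)$ terms below are uniform over them.

We first choose a frame for each bad $X$. Set $M=2\ell$ and $q=\lceil L/M\rceil+1$, so that $L+2\ell\le N\le L+4\ell$. Partition $\mathbb Z^3$ into a grid of blocks of side $M$. Let $G$ be the union of the blocks in which $X$ misses at most a fraction $\theta:=L^{-1/4}$ of the sites. By the isoperimetric inequality in a block, the smaller of $X$ and its complement there has size at most $CM$ times the number of plaquettes inside the block. Consequently,
$$|X\setminus G|\le CMA(X)/\theta=o(L^3),\qquad \sum_i|\pi_iG|\ge3L^2-o(L^2).$$
Choose $3q^2$ grid squares as cells, taking them from the sets $\pi_iG$ for as long as possible. Only $e^{O(L\log L)}$ frames arise in this way.

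Let $Y$ be the core of $X$ for this frame. In a block of $G$, all but a fraction $4\theta$ of the segments in a given direction have at least $3M/4$ sites in $X$. By Item 1 of Proposition 1, these segments have at least $\ell$ sites in $Y$. Thus $n_{\rm short}=o(L^2)$, while $n_{\rm wall}=0$ and $N^2/M=o(L^2)$.

Item 1 also gives $|X\triangle Y|=o(L^3)$. If $A(Y)\le(6+2\eta')L^2$, the two isoperimetric facts place $X$ within $O(\sqrt{\eta'})L^3$ sites of a translate of $Q_L$. For a small $\eta'=\eta'(\eta)>0$ this is impossible. Therefore $A(Y)-6N^2\ge\eta'L^2$. Setting $w:=A(Y)-6N^2+E(Y)$, Lemma 1 and (1) yield
$$n(Y)\le Cw,\qquad H(Y)-H(Q_N)\ge cw$$
for large $L$, where $c$ and $C$ do not depend on $\eta$.

By Item 3, all images contain a common translate of $Q_L$ and lie within distance $\ell$ of $Q_N$. A configuration has at most $CL^3$ contours in that region. By translation invariance, the sum of $W(X')$ over all images is at most $CL^3\mu(\mathcal V_L)$. Items 2 and 4 now give
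$$\sum_{X\text{ bad}}W(X)\le e^{O(L\log L)}\mu(\mathcal V_L)\sum_{w\ge\eta'L^2}e^{(C-c\beta)w}.$$
It suffices to take $\beta_0$ with $c\beta_0\ge C+1$. ∎

## V. Exponential Survival Time

### A. Thermalized Cubes

Define the *defect* of a set $X$ by
$$D(X):=\sum_{i=1}^3\ \max_{v\in[L]^2}\big|[L]\setminus X_i(v)\big|.$$
Each of the three terms is at least $|Q_L\setminus X|/L^2$, so
$$|Q_L\setminus X|\le L^2D(X)/3.\tag{6}$$

Given $\sigma$, reverse the spins inside each contour of diameter less than $\ell$, and let $D(\sigma)$ be the defect of the resulting minus set. It depends only on the spins within distance $\ell+2$ of $Q_L$. A flip at $x$ affects only the contours touching the cube of $x$, so it changes that minus set only within distance $\ell+1$ of $x$. Hence a flip changes $D(\sigma)$ by at most $3(2\ell+3)\le\delta L$.

The *thermalized cube* is the law
$$\nu_L:=\mu(\,\cdot\,|\,\mathcal D_L),\qquad \mathcal D_L:=\{D(\sigma)\le L/2\}.$$
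Its lifetime is $\tau_L:=\inf\{t\ge0:\sum_{x\in Q_L}\sigma_t(x)\ge0\}$.

**Theorem 2 (Survival Time of a Cube).** For every $\epsilon\in(0,1)$ there exists $\beta_1$ such that, for all $\beta\ge\beta_1$ and all large $L$,
$$\mathbb P_{\nu_L}\Big(\tau_L\le e^{(1-\epsilon)4J_2\beta L}\Big)\le e^{-L}.$$

We first find the energy barrier, and then use Proposition 1 to turn it into a free energy barrier.

### B. The Barrier

**Lemma 2 (Energy of a Defect).** If a finite set $Y$ meets every line through $Q_L$, then $E(Y)\ge12L+2D(Y)$.

*Proof:* A *corner* of a finite planar set is a $2\times2$ square containing an odd number of its points. Every row and every column of such squares contains an even number of corners, and the corners determine the set. So a nonempty set has at least four corners, and at least six unless it is a rectangle.

Consider the $L$ slices of $Y$ perpendicular to direction $i$ at heights in $[L]$. Each meets every row and every column through $[L]^2$. If it is a rectangle, it therefore contains $[L]^2$. The number of slices that are not rectangles is thus at least the $i$-th term of $D(Y)$. Corners of these slices are edges of weight 1 in direction $i$. Summing over $i$ gives the claim. ∎

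Let $\mathcal B_L:=\{(1-4\delta)L\le D(\sigma)\le(1-3\delta)L\}$.

**Proposition 2 (Free Energy Barrier).** Let $\Lambda$ be $\mathbb Z^3$ or a box containing all sites within distance $L$ of $Q_L$. For large $\beta$ and $L$, uniformly in $\Lambda$,
$$\mu_\Lambda(\mathcal D_L)\ge e^{-7\beta aL^2},\qquad \mu_\Lambda(\mathcal B_L)\le e^{-(1-9\delta)4J_2\beta L}\mu_\Lambda(\mathcal D_L).$$

*Proof:* Both events are local, so we may assume that $\Lambda$ is finite. Call a contour *major* if its diameter is at least $\ell$ and its interior meets $Q_L$. Let $\mathcal G$ consist of all other contours in $\Lambda$, and let $X(\sigma)$ be the finite set bounded by the major contours of $\sigma$. Then $D(\sigma)=D(X(\sigma))$. For every $X\subset\Lambda$ whose contours are all major,
$$\mu_\Lambda\big(X(\sigma)=X\big)=W(X)\,\mu_\Lambda\big(X(\sigma)=\emptyset\big).\tag{7}$$
By (2), $X(\sigma)=\emptyset$ with probability at least $1/2$, and $X(\sigma)\notin\mathcal X$ with probability at most $e^{-L^3}$. Taking $X=Q_L$ in (7) and using (4) proves the first bound.

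For the second, use the standard frame. Let $X\in\mathcal X$ satisfy $(1-4\delta)L\le D(X)\le(1-3\delta)L$. By Item 1 of Proposition 1, its core $Y$ has $D(Y)\ge(1-7\delta)L$, and every frame line has at least $2\delta L$ sites in $Y\cap Q_L$. In particular, $n_{\rm short}=0$ and $A_{\rm s}=A(Y)-6L^2$.

We claim that $n_{\rm wall}\le CA_{\rm s}$. Each line counted by $n_{\rm wall}$ carries an interval that meets $Q_L$ and extends at least $L/2$ beyond one of its faces. Suppose that $k$ lines do so for a given face. Each of the $\lfloor L/2\rfloor$ slices just beyond this face then contains at least $k/L$ lines that meet $Y$. These are not frame lines, so each crosses at least two surplus plaquettes. Hence $A_{\rm s}\ge k/2$, which proves the claim.

Set $w:=A_{\rm s}+E(Y)-12L\ge0$. Lemma 1 gives $n(Y)\le C(w+L)$. By (1) and Lemma 2, $H(Y)-H(Q_L)$ is at least $2bD(Y)$, and also at least $\min(a,b)w$. Averaging these bounds with weights $1-\delta$ and $\delta$, we get
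$$H(Y)-H(Q_L)\ge(1-8\delta)4J_2L+cw.$$
By Item 3, the image $X'$ is bounded by one major contour and has $D(X')\le3\delta L\le L/2$. Therefore,
$$\begin{aligned}\mu_\Lambda(\mathcal B_L)&\overset{(a)}\le e^{-L^3}+\mu_\Lambda(\mathcal D_L)\sum_Ye^{-\beta(H(Y)-H(Q_L))+Cn(Y)}\\&\overset{(b)}\le e^{-L^3}+\mu_\Lambda(\mathcal D_L)\,e^{CL-(1-8\delta)4J_2\beta L}\sum_{w\ge0}e^{(C-c\beta)w},\end{aligned}$$
where $Y$ ranges over the cores of the above sets, (a) uses (7) and Item 4, and (b) uses Item 2. The result follows for large $\beta$ and $L$. ∎

*Proof of Theorem 2:* Set $\delta=\epsilon/10$. Let $\mathcal N_L$ be the event that more than $L^3/10$ sites of $Q_L$ are enclosed by contours of diameter less than $\ell$. For such a contour, $u_\gamma:=|V(\gamma)\cap Q_L|/\ell\le|\gamma|$. With sums and products over these contours, (2) gives
$$\mathbb E_\mu\exp\Big(\sum_{\gamma\text{ present}}u_\gamma\Big)\le\prod_\gamma\Big(1+(e^{u_\gamma}-1)e^{-\beta a|\gamma|}\Big)\le\exp\Big(\sum_\gamma u_\gamma e^{(1-\beta a)|\gamma|}\Big)\le e^{L^3/(20\ell)}$$
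for large $\beta$. By Markov's inequality, $\mu(\mathcal N_L)\le e^{-L^3/(20\ell)}$.

A trajectory started in $\mathcal D_L$ cannot jump over $\mathcal B_L$. Until it visits $\mathcal B_L\cup\mathcal N_L$, (6) shows that at least a fraction $2/3-1/10>1/2$ of the spins in $Q_L$ are minus.

The event $\mathcal B_L\cup\mathcal N_L$ depends on at most $CL^3$ spins. By reversibility, the stationary process enters it at rate at most $CL^3\mu(\mathcal B_L\cup\mathcal N_L)$. Hence
$$\mathbb P_{\nu_L}(\tau_L\le t)\le(1+CL^3t)\,\frac{\mu(\mathcal B_L)+\mu(\mathcal N_L)}{\mu(\mathcal D_L)}.$$
Since $L^3/\ell$ is of order $L^{5/2}$, Proposition 2 bounds the fraction by $2e^{-(1-9\delta)4J_2\beta L}$. For $t=e^{(1-10\delta)4J_2\beta L}$ the right-hand side is at most $CL^3e^{-4\delta J_2\beta L}\le e^{-L}$. ∎

### C. Slow Relaxation in the Plus Phase

**Corollary 1 (Plus Boundary Conditions).** For large $\beta$ and $n$, the Glauber dynamics in a cube $\Lambda$ of side $n$ with plus boundary conditions has spectral gap at most $e^{-J_2\beta n}$.

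*Proof:* Take $\delta=1/50$ and $L=\lfloor n/3\rfloor$, with $Q_L$ in the middle of $\Lambda$. The event $\{D(\sigma)\le(1-3\delta)L\}$ contains $\mathcal D_L$. It requires a major contour, so its probability is at most $1/2$. Its indicator thus has variance at least $\mu_\Lambda(\mathcal D_L)/2$, and Dirichlet form at most $CL^3\mu_\Lambda(\mathcal B_L)$. Apply Proposition 2 and note that $4(1-9\delta)/3>1$. ∎

**Corollary 2 (Autocorrelation).** For large $\beta$ and $t$, the stationary dynamics in the plus phase satisfies
$$\mathrm{Cov}_\mu\big(\sigma_0(0),\sigma_t(0)\big)\ge\exp\Big(-\frac{4J_1}{J_2^2\beta}\log^2t\Big).$$
In particular, its generator has no spectral gap in $L^2(\mu)$.

*Proof:* Let $P_t$ be the semigroup, $L=\lceil\log t/(2J_2\beta)\rceil$, and $f$ the average spin in $Q_L$. Then
$$\begin{aligned}\mathrm{Cov}_\mu\big(\sigma_0(0),\sigma_t(0)\big)&\overset{(a)}\ge\mathrm{Var}_\mu(P_{t/2}f)\\&\ge\mu(\mathcal D_L)\big(\mathbb E_\mu f-\mathbb E_{\nu_L}f(\sigma_{t/2})\big)^2\overset{(b)}\ge\tfrac18e^{-7\beta aL^2}.\end{aligned}$$
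Here (a) uses reversibility, translation invariance and convexity of the variance. Step (b) uses Proposition 2, the bound $\mathbb E_\mu f\ge1/2$ from (2), and $\mathbb E_{\nu_L}f(\sigma_{t/2})\le e^{-L}$ from Theorem 2 with $\epsilon=1/2$. Since $a<2J_1$, the claim follows. ∎

## VI. Discussion and Future Directions

This work showed that an arbitrarily small edge energy changes both the shape and the lifetime of Ising droplets at low positive temperature. The crystal is an exact cube, and the zero-temperature barrier $4J_2L$ persists to leading order in $\beta$. The reason is that the entropy of the faces depends on their total area only, up to an error controlled by edges and surplus area.

Several questions remain. The first is an upper bound $e^{O(L)}$ on the lifetime, which requires showing that successive layers can be peeled without accumulating a larger barrier. The second is to start from the configuration with minus set exactly $Q_L$. That configuration has too little equilibrium weight for our argument to apply. The third is to extend the theorems up to the corner-rounding temperature. Finally, a proof of logarithmic coarsening after a quench would have to show that the dynamics produces large facets from a disordered start.

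## Appendix A: Construction of the Core

Set $r_k:=\lceil R^{(3/2)^k}\rceil$ and $s_k:=\lfloor r_{k+1}/10\rfloor$ for $k\ge0$, where $R=R(\delta)$ is so large that
$$s_k\ge1000r_k,\qquad\sum_{j\le k}(r_j+1)\le2r_k,\qquad24\sum_{k\ge0}r_k/s_k\le\delta.\tag{8}$$
Let $m$ be the largest integer with $r_{m+1}\le\ell$. Then $s_m\le\ell/10$ and $\log L\le C(3/2)^m$.

**Definition 3 (Bump).** A triple $(i,u,k)$ with $k\le m$ is a *bump* of $X\in\mathcal X$, of direction $i$, center $u$ and level $k$, if:

1. $u\in I_i(X)$;
2. all $v$ with $r_k<\|v-u\|\le s_k$ are regular, with common section $[\alpha:\omega]$;
3. for $v\in B(u,r_k)$, the set $X_i(v)\triangle[\alpha:\omega]$ lies within distance $r_k$ of $\{\alpha,\omega\}$.

Its two *boxes* are the balls of radius $r_k$ around $(u,\alpha)_i$ and $(u,\omega)_i$. *Erasing* the bump replaces $X_i(v)$ by $[\alpha:\omega]$ for all $v\in B(u,r_k)$.

An erasure changes $X$ only in the two boxes. Each box is surrounded by a connected flat *ring* of plaquettes, crossed by the lines with $\|v-u\|=r_k+1$. Among the sites at distance 1 from the box, $X$ agrees with a half-space. So, both before and after the erasure:

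> (R) Every plaquette of the boundary that touches a box, without being contained in it, belongs to its ring.

Here a box is viewed as a closed subset of $\mathbb R^3$.

**Lemma 3 (Effect of an Erasure).** Erasing $(i,u,k)$ makes all of $B(u,s_k)$ regular in direction $i$. It leaves unchanged every line of another direction whose section is an interval of at least $\ell$ integers. All regular points stay regular, and the resulting set lies in $\mathcal X$.

*Proof:* The first claim follows from the definition, since cells and $\Lambda$ are convex.

Consider a line of another direction that passes over $B(u,r_k)$. Its two sites just outside this square have the same $i$-th coordinate, so they are both in $X$ or both outside. The erasure gives the $2r_k+1$ sites between them that same status. If the section is an interval of at least $\ell>2r_k+1$ integers, they had it already. This proves the second claim, and regularity is therefore preserved.

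New sites lie between old ones, so the set stays in $\Lambda\cap B(0,L^3)$. By (R), each new contour is an old one or contains a ring. A line through the rings crosses only two plaquettes, and it crosses each contour an even number of times. Hence both rings lie in one contour, whose diameter is at least $\ell$. ∎

Erase bumps according to any fixed rule until none is left, and call the result $Y$. The process ends because each erasure decreases $\sum_i|I_i|$.

By Lemma 3, the centers of two erased bumps with the same direction and the same level $k$ are more than $s_k$ apart. Fix a segment of $\lambda\ge\ell$ sites in direction $j$, and a level $k$. For each $i\ne j$, at most $3\lambda/s_k$ centers of direction $i$ lie within $r_k$ of the projected segment. Each of these bumps covers at most $3r_k$ of its sites. At most one bump of direction $j$ meets the segment, and it covers at most $6r_k$ sites. By (8), all boxes together cover at most
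$$24\lambda\sum_kr_k/s_k\le\delta\lambda\tag{9}$$
sites of the segment. This is the first part of Item 1. The second is proved in Appendix C.

## Appendix B: Counting the Cores

We prove Item 2 by describing a core $Y$ of complexity $n$ with $Cn$ bits. Fix a direction $i$ and write $I=I_i(Y)$.

**Lemma 4 (Isolated Irregularities).** Let $u\in I$ and $k\le m$. Suppose that $I$ has no point $v$ with $r_k<\|v-u\|\le s_k$. Then at least $r_k$ edges of weight 1 in direction $i$ project to within distance $r_k+1$ of $u$.

*Proof:* The rim of the cell of $u$ is connected, lies in $I$, and has diameter greater than $2s_k$. So it avoids $B(u,s_k)$. The annulus is therefore regular, with a common section $[\alpha:\omega]$.

Call a height $z$ *dirty* if $z\in Y_i(v)\triangle[\alpha:\omega]$ for some $v\in B(u,r_k)$. The slice at a dirty height has a corner in $B(u,r_k+1)$, so it suffices to find $r_k$ dirty heights.

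Since $(i,u,k)$ is not a bump, some dirty height $z$ is farther than $r_k$ from both $\alpha$ and $\omega$. Let $J$ be the maximal interval of dirty heights containing $z$. If $|J|<r_k$, then $Y$ is constant on the sites at distance 1 from $B(u,r_k)\times J$, and takes the other value somewhere inside. It then has a contour of diameter at most $2r_k+1<\ell$, contradicting $Y\in\mathcal X$. ∎

### A. Encoding the Irregular Points

Let $U_0:=I$. For $k\le m$, let $U_{k+1}$ be a maximal subset of $U_k$ whose points are more than $3s_k$ apart. Since $3s_k+r_k/2\le r_{k+1}/2$, induction shows that every point of $I$ is within $r_k/2$ of $U_k$.

The balls $B(u,3s_k/2)$, $u\in U_{k+1}$, are disjoint. If Lemma 4 applies to $u$, its ball accounts for $r_k$ edges. Otherwise some $v\in I$ has $r_k<\|v-u\|\le s_k$, and the ball contains a second point of $U_k$. Thus
$$|U_{k+1}|\le|U_k|/2+n/r_k.$$
As $\sum_k2^k/r_k<\infty$, this gives $|U_k|\le C2^{-k}n$.

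Listing $U_{m+1}$ takes $C\log L\le C(3/2)^m$ bits per point. Given $U_{k+1}$, describe $U_k$ by assigning each of its points to a point of $U_{k+1}$ within distance $3s_k$, and listing the displacements group by group. This takes $C\log r_{k+1}\le C(3/2)^k$ bits per point of $U_k$. The total is at most $Cn\sum_k(3/4)^k\le Cn$.

### B. Encoding the Surface

The interior of a contour of diameter at least $\ell$ meets at least $\ell$ parallel slices, each of which has a corner. So $Y$ has at most $n/\ell$ contours. Specifying one plaquette of each takes $C(n/\ell)\log L\le Cn$ bits.

Now suppose that $I_1,I_2,I_3$ are known, and explore each contour from its specified plaquette in a fixed order. If the current plaquette is crossed by a regular line, the plaquettes of $\partial Y$ touching it are exactly its eight coplanar neighbors, and nothing needs to be recorded. Otherwise, record which touching plaquettes are present, using $C$ bits. The second case occurs at most $n$ times. This determines $\partial Y$, and hence $Y$. ∎

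## Appendix C: Transporting the Bumps

Fix a core $Y$ and write $Q=Q_N$. We define a set of positions near the flat parts of $\partial Y$, and a copy of it near $\partial Q$. Both depend only on $Y$ and the frame.

### A. Slots

For $v\in S_i$, let $\rho_i(v)$ be the minimum of $\ell$ and the distance from $v$ to $I_i(Y)$. A *slot* is a tuple $\xi=(i,v,\pm,h)$ with $h\in\mathbb Z$ and
$$100(1+|h|)\le\rho_i(v)=:\rho(\xi).$$
If $Y_i(v)=[\alpha:\omega]$, its position is $f_Y(\xi):=(v,\omega+h)_i$ for the sign $+$, and $f_Y(\xi):=(v,\alpha-h)_i$ for the sign $-$.

Tile the three projections of $Q$ by $M\times M$ squares, and match these bijectively with the cells. For each cell $T$, choose a lattice isometry $g_T$ that maps the lines over $T$ to the lines over its square. For the standard frame take the identity. If $v\in T$, define $f_Q(\xi)$ by applying the previous rule to $g_T^{-1}Q$ in place of $Y$, and then applying $g_T$.

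**Lemma 5 (Slots Do Not Interfere).** Let $Z\in\{Y,Q\}$, and let $\xi=(i,v,\pm,h)$ be a slot with $\rho=\rho(\xi)$. In $B(f_Z(\xi),\rho/4)$, the set $Z$ is a half-space. If $f_Z(\xi')$ lies in this ball, then $\xi'$ has the same direction and sign as $\xi$, and its point $v'$ satisfies $\|v'-v\|\le\rho/4$.

*Proof:* Let $x$ and $x'$ be the positions of $\xi$ and $\xi'$ with $h$ and $h'$ replaced by 0. All points within $\rho-1$ of $v$ are regular and lie in one cell. The corresponding lines meet $Z$ in a common interval of at least $\ell\ge\rho$ sites. Hence $Z$ is a half-space in $B(x,\rho-1)$, and similarly in $B(x',\rho'-1)$, where $\rho'=\rho(\xi')$. Moreover,
$$\|x-x'\|\le\frac\rho{100}+\frac\rho4+\frac{\rho'}{100}\le\max(\rho,\rho')-2.$$
The boundary plaquettes at $x$ and $x'$ thus lie in one of these two balls, and have the same outward normal. So the two lines are parallel and at distance at most $\rho/4$. They therefore come from the same cell, and the signs agree. ∎

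In particular, $f_Y$ and $f_Q$ are injective.

**Lemma 6 (Bumps Occupy Slots).** Let $X$ have core $Y$. Every site within distance 1 of a box of an erased bump $(i,u,k)$ equals $f_Y(\xi)$ for a slot with $\rho(\xi)\ge997r_k$.

*Proof:* After this erasure, all of $B(u,s_k)$ stays regular, and so keeps a common section. By Lemma 3, that section changes only when a bump $(i,u',k')$ with $\|u-u'\|\le r_{k'}$ is erased. This happens at most once per level, and moves each endpoint by at most $r_{k'}+1$.

Let $k^*$ be the largest among $k$ and these levels, and set $r=r_{k^*}$. By (8), each endpoint moves by at most $2r$ in total. Also, $B(u,s_{k^*}-r)$ is regular for $Y$. A site $(v,z)_i$ within distance 1 of a box therefore has $\rho_i(v)\ge s_{k^*}-3r\ge997r$. Its height $z$ is within $4r$ of an endpoint of $Y_i(v)$. Since $100(1+4r)\le997r$, it is the position of a slot. ∎

There are at most $C\ell L^2$ slots, which completes Item 1.

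### B. The Image

Define
$$X':=Q\,\triangle\,f_Q\big(f_Y^{-1}(X\triangle Y)\big).\tag{10}$$
By Lemmas 5 and 6, $X$ can be recovered from $(Y,X')$. The set $X'\triangle Q$ lies within distance $\ell/2$ of $\partial Q$. For the standard frame, each box is translated along its own direction. The count (9) thus applies to $X'\triangle Q$ as well.

For a slot $\xi$ over the cell $T$, let $g_\xi$ be the isometry that has the same linear part as $g_T$ and sends $f_Y(\xi)$ to $f_Q(\xi)$. Applying Lemma 5 to both $Y$ and $Q$ gives the following.

> (L) On $B(f_Y(\xi),\rho(\xi)/4)$, the isometry $g_\xi$ identifies $Y$ with $Q$, the slot positions with the corresponding slot positions, and hence $X$ with $X'$.

To show that $\partial X'$ is connected, let $X=X^0,X^1,\dots,X^J=Y$ be the sequence of erasures. Define $(X^j)'$ by (10), and note that (L) holds for every $j$. We argue backwards from $(X^J)'=Q$.

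By Lemma 6, each box of the erasure from $X^j$ to $X^{j+1}$, with its neighboring sites, lies in one ball of (L). Since $X^j$ has no contour of diameter less than $\ell$, (R) shows that each plaquette of $\partial X^j$ in this box is joined to its ring within the box. By (L), the same holds for $(X^j)'$ and the image box. Passing from $(X^{j+1})'$ to $(X^j)'$ thus adds only plaquettes joined to the rings. Any path that used the removed plaquettes can be rerouted along a ring. Connectivity is preserved, and Item 3 follows.

### C. Comparing the Weights

The difference $H(X)-H(Y)$ is a sum of plaquette and edge terms, each involving a site of $X\triangle Y$. Divide each term equally among its sites in $X\triangle Y$. The share of a site depends only on $X$ and $Y$ within distance 1 of it. By (L),
$$H(X)-H(Y)=H(X')-H(Q).\tag{11}$$

It remains to compare the terms $\psi$. Each plaquette of $\partial X$ has one adjacent site in $X$, its *inner site*. If this site is $f_Y(\xi)$, match the plaquette $p$ with $g_\xi p$. By (L), this is a bijection onto the plaquettes of $\partial X'$ whose inner site lies in the range of $f_Q$.

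By Lemma 6, an unmatched plaquette of $\partial X$ has neither of its sites in $X\triangle Y$. It is thus a plaquette of $\partial Y$, and its line is not a frame line or has $\rho_i<100$. There are at most $Cn(Y)$ of these. Likewise, an unmatched plaquette of $\partial X'$ belongs to $\partial Q$ and corresponds to a frame line with $\rho_i<100$. Since $|\psi|\le1$, all unmatched plaquettes contribute at most $Cn(Y)$.

Now take a matched pair, and write $\rho=\rho(\xi)$. A cluster with $\|K\|\le\rho/4-3$ that touches either plaquette lies in the corresponding ball of (L), together with all plaquettes touching it. Both balls are inside $\Lambda$, and the contours of $K$ have diameter less than $\ell$, so $K\subset\mathcal G$. These clusters contribute equally to the two sides. By (3),
$$\big|\psi(p,X)-\psi(g_\xi p,X')\big|\le2e^{3-\rho/4}.$$

A point with $\rho_i(v)=\rho$ carries at most $\rho$ slots, each with at most six plaquettes. For $1\le\rho<\ell$ there are at most $8\rho|I_i(Y)|$ such points. The matched pairs therefore contribute at most
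$$C\sum_i|I_i(Y)|\sum_{\rho\ge1}\rho^2e^{-\rho/4}+CL^2\ell e^{-\ell/4}\le Cn(Y).$$
Together with (11), this proves (5) and completes the proof of Proposition 1. ∎
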